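\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{fact}[thm]{Fact}
\newtheorem{context}[thm]{Context}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{construction}[thm]{Construction}
\newtheorem{observation}[thm]{Observation}
\newtheorem{conclusion}[thm]{Conclusion}

\newcommand{\ind}{\mathrel{\downarrow}}
\newcommand{\dep}{\mathrel{\not\downarrow}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Cb}{\operatorname{Cb}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\lab}[2]{\langle #1,#2\rangle}

\title{Regular Types and Finite Rank in\\ $\aleph_0$-Categorical Simple Theories}
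\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Context}

In this paper $T$ is a complete, simple, $\aleph_0$-categorical theory in a countable language. We show that if $T$ is supersimple then it has finite $\SU$-rank. We assume the elementary theory of forking as presented in \cite{Wagner}; the other facts we need are stated at the end of this section.

Lachlan \cite{Lachlan} proved that a superstable $\aleph_0$-categorical theory is $\omega$-stable, and Cherlin, Harrington and Lachlan \cite{CHL} proved that it then has finite rank. Their argument rests on the local modularity of $\aleph_0$-categorical strongly minimal sets. Generic structures limit how far this picture extends. Hrushovski built an $\aleph_0$-categorical stable pseudoplane which is not superstable \cite{Hplane}, and later an $\aleph_0$-categorical structure of $\SU$-rank one which is not locally modular \cite{Hsimple}. The second example closes the route of \cite{CHL} for simple theories, but it leaves the finiteness of rank undecided.

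That problem is one about regular types, since a type of rank $\omega$ is regular and orthogonal to all types of rank one. Baldwin and Shelah \cite{BS} studied orthogonality and regularity in stable generic structures. For the Shelah--Spencer theories they showed that every regular type has dimension zero, and the type of dimension zero which they constructed is minimal. Evans and Wagner \cite{EW} proved that if $T$ is CM-trivial, as the usual generic structures are, then every finitely based regular type is nonorthogonal to a type of rank one. They obtained finite rank for supersimple $\aleph_0$-categorical theories which are CM-trivial, and also for supersimple $\aleph_0$-categorical groups. Baldwin, Freitag and Mutchnik \cite{BFM} obtained it for simple theories with quantifier elimination in a finite relational language. To our knowledge the general case has remained open. We prove it, together with the statement about regular types, with no geometric hypothesis.

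\begin{thm}\label{main}
Let $T$ be simple and $\aleph_0$-categorical, let $B$ be the algebraic closure in $T^{eq}$ of a finite set, and let $p$ be a complete type over $B$ in finitely many variables.
\begin{enumerate}
\item If $p$ is regular, then forking over $B$ is a definable equivalence relation on the realizations of $p$, and the class of a realization, as an imaginary element, has $\SU$-rank one over $B$.
\item $\SU(p)$ is either finite or $\infty$.
\end{enumerate}
In particular, every supersimple $\aleph_0$-categorical theory has finite $\SU$-rank.
\end{thm}

The task is to show that the geometry of a regular type has no infinite line. Section~\ref{indep} contains four lemmas on canonical bases. In Section~\ref{group} we attach a definable group to an internal type and use its nilpotence to exclude doubly transitive behavior. In Section~\ref{lines} we show that an infinite line would produce such behavior. Theorem~\ref{main} is deduced in Section~\ref{rank}.

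The group of Section~\ref{group} is a version of the binding group of stability theory. The device of making a multivalued operation single valued by carrying along one more generic element is the blow-up of Ben-Yaacov, Toma\v{s}i\'c and Wagner \cite{BTW}. Groups obtained in this way were applied to $\aleph_0$-categorical theories by Toma\v{s}i\'c and Wagner \cite{TW}, who proved that finitely based pseudolinear regular types are locally modular. We give a direct construction which does not depend on those papers.

\begin{notation}
We work in a large saturated model of $T^{eq}$, so a finite tuple counts as an element. We write $A\ind_B C$ for forking independence. A set is \emph{closed} if it is algebraically closed. A closed set is \emph{finitely generated}, abbreviated f.g., if it is the algebraic closure of one element. Such a set has only finitely many elements in each sort. When we take conjugates of closed sets we regard them as enumerated. A set or relation is \emph{$B$-invariant} if it is preserved by every automorphism which fixes $B$ pointwise.
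\end{notation}

\begin{defn}
Types $p$ over $A$ and $q$ over $B$ are \emph{orthogonal} if $a\ind_D b$ whenever $D\supseteq AB$, $a$ realizes a nonforking extension of $p$ to $D$, and $b$ realizes a nonforking extension of $q$ to $D$. A nonalgebraic type is \emph{regular} if it is orthogonal to each of its forking extensions.
\end{defn}

\begin{fact}\label{simple}
The following hold in any simple theory; see \cite{KP,Wagner}. Let $B\subseteq A$.
\begin{enumerate}
\item $a\ind_B A$ if and only if $\tp(a/A)$ and $\tp(a/B)$ have the same local ranks $D(\cdot,\varphi,k)$.
\item If an infinite Morley sequence in $\tp(a/A)$ is independent over $B$, then $a\ind_B A$.
\item If $\SU(a/Bb)$ and $\SU(b/B)$ are finite, then so is $\SU(ab/B)$.
\end{enumerate}
\end{fact}

\begin{fact}\label{basic}
Let $B$ be f.g.\ closed.
\begin{enumerate}
\item Every $B$-invariant relation on a finite product of sorts is $B$-definable.
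\item (Independence theorem.) Suppose $A_1\ind_B A_2$, $a_1\equiv_B a_2$, and $a_i\ind_B A_i$ for $i=1,2$. Then there is $a$ with $a\ind_B A_1A_2$ and $a\equiv_{BA_i}a_i$ for $i=1,2$.
\item For each $a$ there is an element $c=\Cb(a/B)$ of $B$ such that, for closed $C\subseteq B$, we have $a\ind_C B$ if and only if $c\in C$. This element is algebraic over a finite initial segment of any infinite Morley sequence in $\tp(a/B)$.
\end{enumerate}
\end{fact}

These are the results of \cite{KP} and \cite{HKP} combined with the Ryll-Nardzewski theorem. No hyperimaginaries occur, for the following reason. On a given sort, equality of Lascar strong type over a finite set is invariant, hence definable, and so has finitely many classes. Thus $\tp(a/B)$ is isolated and is equivalent to an amalgamation base over a single element $b$. Its canonical base is the class of $b$ under an invariant equivalence relation, which is again definable.

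\begin{fact}[Macpherson \cite{Mac}]\label{nilp}
An $\aleph_0$-categorical group whose theory does not have the strict order property is nilpotent-by-finite.
\end{fact}

This applies to every group definable in $T^{eq}$.

\section{Independence and Canonical Bases}\label{indep}

The arguments of this section are of a familiar kind. We give them in the forms needed later.

\begin{lemma}\label{chain}
If $B$ is f.g.\ closed, there is a finite bound on the lengths of chains of closed subsets of $B$. In particular, every closed subset of $B$ is finitely generated.
\end{lemma}

\begin{proof}
Let $B=\acl(b)$. For closed $C\subseteq B$ choose $b_C\equiv_C b$ with $b_C\ind_C b$, so that $C=\acl(b)\cap\acl(b_C)$. Suppose $C\subseteq C'$ and $bb_C\equiv bb_{C'}$. Then an automorphism maps $C$ onto $C'$. The two sets have the same finite number of elements in each sort, so $C=C'$. Hence the length of a chain is at most the number of $2$-types in the sort of $b$.
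\end{proof}

\begin{lemma}\label{embedded}
Let $B\subseteq D$ be f.g.\ closed, and let $S\supseteq B$ be closed and $B$-invariant. Then $D\ind_{D\cap S}S$.
\end{lemma}

\begin{proof}
If $s\in S$, a Morley sequence in $\tp(s/D)$ lies in $S$. So $\Cb(s/D)\in D\cap S$.
\end{proof}

The next lemma is Hrushovski's argument for the existence of internal quotients; for simple theories see \cite{Wagner}.

\begin{lemma}\label{copy}
Let $B\subseteq D$ be f.g.\ closed, and suppose $a\ind_B D$ and $a\dep_D k$. Let $A$ be any small set. Then there are $u\in\acl(Ba)\setminus B$ and conjugates $D_1k_1,\dots,D_nk_n$ of $Dk$ over $\acl(Ba)$ such that
\[
u\dep_D k,\qquad u\in\acl(D_1k_1\dots D_nk_n),\qquad D_1\dots D_n\ind_B aA .
\]
\end{lemma}

\begin{proof}
Let $D=\acl(d)$ and $u=\Cb(dk/\acl(Ba))$. Then $Dk\ind_{Bu}a$ and $u\ind_B D$. If $u\ind_D k$, then $u\ind_B Dk$ and hence $a\ind_B Dk$, contrary to hypothesis. So $u\dep_D k$, and in particular $u\notin B$.

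Take a Morley sequence $(D_ik_i)$ in the type of $Dk$ over $\acl(Ba)$, independent from $A$ over $Ba$. Then $u$ is algebraic over its first $n$ terms for some $n$. The $D_i$ are independent over $Ba$ and each is independent from $a$ over $B$. Therefore $D_1\dots D_n\ind_B a$, and the last assertion follows by transitivity.
\end{proof}

When applying this lemma we call $B$ the \emph{base}, and write $\bar D$ for $D_1\dots D_n$.

Finally we show that a generic walk in a definable bipartite graph forgets its starting point after finitely many steps.

\begin{lemma}\label{walk}
Let $X$ and $Y$ be f.g.\ closed and let $E=X\cap Y$. There is a sequence $X_0,Y_1,X_1,\dots,Y_n,X_n$ such that
\begin{enumerate}
\item each of the pairs $(X_{i-1},Y_i)$ and $(X_i,Y_i)$ is conjugate to $(X,Y)$ over $E$;
\item each term is independent from all earlier terms over its immediate predecessor;
\item $X_n\ind_E X_0$.
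\end{enumerate}
\end{lemma}

\begin{proof}
By extension there is an infinite sequence satisfying 1) and 2). By transitivity, the terms after any given term are independent over it from the terms before it. Let $x_i\in X_i$ correspond to a fixed generator of $X$. There are only finitely many $2$-types in this sort, so $x_0x_n\equiv x_0x_m$ for some $0<n<m$. Put $W=\acl(X_nY_{n+1}\dots X_m)$.

Since $x_0\ind_{X_n}W$, the local ranks of $x_0$ over $W$ are the same as those over $x_n$, and hence the same as those over $x_m$. So $x_0\ind_{X_m}W$ as well, and $\Cb(x_0/W)\in X_n\cap X_m$. As $X_n\ind_{Y_{n+1}}X_m$, we have $X_n\cap X_m\subseteq X_n\cap Y_{n+1}=E$. Thus $x_0\ind_E W$.
\end{proof}

\section{Constructing a group from an internal type}\label{group}

The aim of this section is the following result. In a stable theory it would say that a binding group cannot be transitive on all the types of pairs.

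\begin{thm}\label{pairs}
Let $B$ be f.g.\ closed and let $S\supseteq B$ be closed and $B$-invariant. Suppose that $u\notin B$, and that $u\in\acl(DS)$ for some f.g.\ closed $D\supseteq B$ with $u\ind_B D$. Then $\tp(u/B)$ has realizations $u',u''$ with $u'u''\dep_B S$.
\end{thm}

The proof is by contradiction.

\begin{assumption}\label{assume}
For the rest of the section, $u'u''\ind_B S$ for all realizations $u',u''$ of $\tp(u/B)$.
\end{assumption}

In particular $u\ind_B S$, so $u\notin S$. The assumption is preserved if we replace $B$ by a larger f.g.\ closed subset of $S$.

\begin{lemma}\label{frames}
After such a replacement, there is a finite tuple $f$ with first coordinate $u$ such that $f\ind_B S$ and any two realizations of $\tp(f/B)$ are interalgebraic over $S$.
\end{lemma}

\begin{proof}
Choose $s\in S$ with $u\in\acl(Ds)$ and let $c=\Cb(us/D)$. Then $u\in\acl(cs)$. Let $(u_is_i)_{i<\omega}$ be a Morley sequence in $\tp(us/D)$ with $u_0=u$. The $s_i$ lie in $S$ and the $u_i$ are independent over $B$. For some $n$, $c$ is algebraic over any $n$ consecutive terms. So $f=(u_0,\dots,u_{n-1})$ and $f'=(u_n,\dots,u_{2n-1})$ satisfy
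\[
\acl(fS)=\acl(cS)=\acl(f'S),\qquad f\ind_B f' .
\]
Interalgebraicity over $S$ is a $B$-invariant equivalence relation, so it is $B$-definable. The class of $f$ lies in $\dcl(Bf)\cap\dcl(Bf')\subseteq B$. Hence this class contains every realization of $\tp(f/B)$. Now replace $B$ by $\acl(Bf)\cap S$ and use Lemmas~\ref{chain} and~\ref{embedded}.
\end{proof}

\begin{defn}
A \emph{frame} is a realization of $\tp(f/B)$. For frames $f,h$ let
\[
\lab fh=\acl(Bfh)\cap S .
\]
\end{defn}

Since $S$ is $B$-invariant, every frame is independent from $S$ over $B$.

\begin{lemma}\label{labels}
Let $f,h,h',k$ be frames.
\begin{enumerate}
\item $\acl(Bfh)=\acl(f\lab fh)=\acl(h\lab fh)$.
\item If $h\ind_{Bfk}h'$, then
\[
\lab fk=\acl\bigl(\lab fh\lab hk\bigr)\cap\acl\bigl(\lab f{h'}\lab{h'}k\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{embedded}, $fh\ind_{\lab fh}S$. As $f$ and $h$ are interalgebraic over $S$, they are interalgebraic over $\lab fh$. This gives 1).

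Let $A=\acl(\lab fh\lab hk)$. By 1), $\acl(Bfhk)=\acl(hA)$. Since $h\ind_A S$, it follows that $\acl(Bfhk)\cap S=A$. The same holds with $h'$ in place of $h$. Finally $\acl(Bfhk)\cap\acl(Bfh'k)=\acl(Bfk)$ by independence.
\end{proof}

Each set $\lab fh$ can be coded by an element, namely the class of $(f,h)$ under the $B$-definable equivalence relation $\lab fh=\lab{f'}{h'}$. The set is finitely generated and is finite in each sort, so it is interalgebraic with its code over $B$. We identify the two. Thus $\lab fh$ may be regarded as an element of $S\cap\dcl(Bfh)$.

\begin{construction}
Fix frames $f^1\ind_B f^2$. Let $C=\lab{f^1}{f^2}$ and let $\pi=\tp(f^1f^2/C)$. From now on $f,g,h,k$ denote realizations of $\pi$, with components $f=(f^1,f^2)$ and so on, and $u(f)$ is the first coordinate of $f^1$. Let $m(f,h)$ be the $2\times2$ matrix with entries $\lab{f^i}{h^j}$. Put
\[
\Gamma=\{m(f,h): f\ind_C h\}.
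\]
This set is $C$-definable. \emph{For the rest of the section we work over $C$, except where the base $B$ is shown.} Since $f\in\acl(f^1C)$, Lemma~\ref{labels} gives, for all $f$ and $h$,
\begin{equation}\label{mprop}
f\ind S,\qquad m(f,h)\in S\cap\dcl(fh),\qquad \acl(fh)=\acl(f,m(f,h))=\acl(h,m(f,h)).
\end{equation}
\end{construction}

\begin{lemma}\label{chunk}
\mbox{}
\begin{enumerate}
\item For independent $f,h,k$, the matrix $m(f,k)$ depends only on $m(f,h)$ and $m(h,k)$.
\item Elements $a_1,\dots,a_n$ of $\Gamma$ are independent if and only if there are independent $f_0,\dots,f_n$ with $a_i=m(f_{i-1},f_i)$ for each $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) The frames $f^i$ and $k^j$ are independent over $C$, and each is independent from $C$ over $B$. So $f^ik^j\ind_B C$, and hence $f^ik^j\ind_B h$. It follows that $h^1\ind_{Bf^ik^j}h^2$. Now Lemma~\ref{labels} computes $\lab{f^i}{k^j}$ from the entries of the two given matrices.

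2) Suppose the $f_i$ are independent. Then $a_i\ind_{f_{i-1}}f_0\dots f_{i-1}$, and $a_i\ind f_{i-1}$ by \eqref{mprop}. So $a_i\ind a_1\dots a_{i-1}$.

For the converse, use induction on $n$; the case $n=1$ is the definition of $\Gamma$. Suppose $f_0,\dots,f_{n-1}$ have been found, and write $a_n=m(f,h)$ with $f\ind h$. By \eqref{mprop}, $f_{n-1}\ind a_1\dots a_{n-1}$ and $f\ind a_n$. By the independence theorem we may assume that $f=f_{n-1}$ and $f\ind a_1\dots a_n$. Then $a_n\ind fa_1\dots a_{n-1}$, so $a_n\ind f_0\dots f_{n-1}$ by \eqref{mprop}. As $h\in\acl(fa_n)$ and $h\ind f$, we may take $f_n=h$.
\end{proof}

For independent $a,b\in\Gamma$, write $a=m(f,h)$ and $b=m(h,k)$ with $f,h,k$ independent, and define $a*b=m(f,k)$. Let $a^{-1}=m(h,f)$ be the transpose of $a$. By Lemma~\ref{chunk}, $a*b$ is a well defined element of $\Gamma\cap\dcl(ab)$, and it is independent from $a$ and from $b$. The same lemma shows that for independent $a,b,c$,
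\begin{equation}\label{laws}
(a*b)*c=a*(b*c),\qquad a^{-1}*(a*b)=b,\qquad (a*b)*b^{-1}=a .
\end{equation}
We now pass from this generic operation to a group by the method of Weil \cite{Weil}; compare the group chunk theorem in \cite{Wagner}.

\begin{lemma}\label{cocycle}
There are a definable group $G\subseteq S$ and a definable map $(f,h)\mapsto[f,h]\in G$, defined on all pairs of realizations of $\pi$, such that
\[
[f,h][h,k]=[f,k],\qquad h\in\acl(f,[f,h]).
\]
Moreover, $G$ is nilpotent.
\end{lemma}

\begin{proof}
If $w=a_1\dots a_n$ is a word in the letters of $\Gamma$ and $x\in\Gamma$ is independent from $w$, put $x\cdot w=(\cdots(x*a_1)*\cdots)*a_n$. By induction on $n$ this is defined, and it is independent from any set which contains the letters of $w$ and is independent from $x$. Write $w\approx w'$ if $x\cdot w=x\cdot w'$ for some $x\ind ww'$.

The equation then holds for every such $x$. Indeed, let $y\ind xww'$ and $t=y*x^{-1}$. Then $t\ind xww'$ and $y=t*x$, so repeated use of \eqref{laws} gives
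\[
y\cdot w=t*(x\cdot w)=t*(x\cdot w')=y\cdot w' .
\]
An arbitrary $y\ind ww'$ can be compared with $x$ through a third element independent from everything.

It follows that $\approx$ is a congruence on the monoid of words. By \eqref{laws}, the quotient $G$ is a group, distinct letters have distinct classes, and $ab\approx a*b$ for independent $a,b$. For any word $w$ and any letter $t\ind w$ we have $w\approx t^{-1}(t\cdot w)$. So $G$ is the quotient of $\Gamma^2$ by an invariant equivalence relation, and its multiplication is invariant. Hence $G$ is definable and is contained in $S$. We regard $\Gamma$ as a subset of $G$.

Define $[f,h]=m(f,k)m(k,h)$, where $k\ind fh$. If $k'\ind fhk$, then $m(f,k')=m(f,k)m(k,k')$ and $m(k',h)=m(k,k')^{-1}m(k,h)$. So the definition does not depend on $k$, and the first displayed identity follows. Since $m(k,h)=m(k,f)[f,h]$, we have $h\in\acl(k,f,[f,h])$. As $k\ind fh$, this gives $h\in\acl(f,[f,h])$.

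By Fact~\ref{nilp}, $G$ has a largest normal nilpotent subgroup $G_0$, and $G_0$ has finite index. It is characteristic, hence definable. The condition $[f,h]\in G_0$ defines an equivalence relation on $\pi$ with finitely many classes. As $\pi$ is a complete type over a closed set, there is only one class. Thus $\Gamma\subseteq G_0$ and $G=G_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pairs}]
Let $1=Z_0\leq Z_1\leq\dots\leq Z_r=G$ be the upper central series. Write $f/Z_i$ for the class of $f$ under the definable equivalence relation $[f,h]\in Z_i$. By Lemma~\ref{cocycle}, $f/Z_0$ is interalgebraic with $f$, while $f/Z_r$ is algebraic. Since $u(f)$ is not algebraic, there is $i<r$ with
\[
u(f)\in\acl(f/Z_i),\qquad u(f)\notin\acl(f/Z_{i+1}).
\]
As $\pi$ is complete, this holds for every $f$.

Fix $f$ with $u(f)=u$, and let $A=\acl(f/Z_{i+1})$. Choose $f'\equiv_A f$ with $f'\ind_A f$. Put $u'=u(f')$ and $z=[f,f']$. Then $z\in Z_{i+1}$. Also $u'\notin\acl(u)$, since $\acl(f)\cap\acl(f')=A$. We show that $u'\in\acl(uz)$.

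Choose $g\equiv_u f$ with $g\ind_u f$, and let $a=[f,g]$. As $a\in S$, we have $a\ind f$. Apply the independence theorem over $A$ to $\tp(a/Af)$ and its conjugate over $Af'$. After moving $a$ and $g$ over $Af$, we may then assume that $a\ind ff'$ and $af'\equiv af$. So there is $g'$ with $[f',g']=a$ and $u(g')=u'$. Now
\[
[g,g']=[g,f][f,f'][f',g']=a^{-1}za\in zZ_i .
\]
Hence $g'/Z_i\in\dcl(gz)$, and so $u'\in\acl(gz)$. Also $u'\in\acl(fz)$, because $f'\in\acl(fz)$.

We have $z\ind f$, since $z\in S$, and we have $a\ind fz$. Therefore $z\ind fa$, and so $z\ind fg$. Together with $f\ind_u g$ this yields $f\ind_{uz}g$. Thus
\[
u'\in\acl(fz)\cap\acl(gz)=\acl(uz).
\]
Restoring the base $C\subseteq S$, we have shown that $u'\in\acl(uS)\setminus\acl(Bu)$. This contradicts Assumption~\ref{assume}.
\end{proof}

\section{Lines in Forking Geometries}\label{lines}

\begin{defn}
Let $B$ be f.g.\ closed and let $P$ be a $B$-definable set disjoint from $B$. For $A\subseteq P$ put $\cl(A)=\{x\in P:x\dep_B A\}$. We call $P$ a \emph{forking pregeometry} over $B$ if $\cl(\cl(A))=\cl(A)$ for all $A\subseteq P$. It is a \emph{forking geometry} if, in addition, any two distinct elements of $P$ are independent over $B$.
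\end{defn}

The other axioms for a pregeometry follow from the properties of forking, and independence in the sense of $\cl$ is independence over $B$. In particular, $\cl(x)=\cl(y)$ defines an equivalence relation on $P$. Write $\hat x$ for the class of $x$, and $\hat P$ for the set of classes.

\begin{lemma}\label{reduce}
Let $P$ be a forking pregeometry over $B$.
\begin{enumerate}
\item A sequence $x_1,\dots,x_n$ from $P$ is independent over $B$ if and only if $\hat x_1,\dots,\hat x_n$ is. Consequently $\hat P$ is a forking geometry over $B$, and $x\in\cl(A)$ if and only if $\hat x\in\cl(\hat A)$.
\item If $A\subseteq P$ is finite, then $P\setminus\cl(A)$ is a forking pregeometry over $\acl(BA)$, in which the closure of $A'$ is $\cl(AA')\setminus\cl(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Independence of the $x_i$ implies that of the $\hat x_i$. Conversely, suppose the $\hat x_i$ are independent. Choose $y_i\equiv_{B\hat x_i}x_i$ successively, so that $y_i$ is independent over $B\hat x_i$ from all the $\hat x_j$ and the earlier $y_j$. The $y_i$ are then independent over $B$. Since $\cl(y_i)=\cl(x_i)$, so are the $x_i$. Each $x$ has infinitely many independent conjugates over $B$, so $\hat x\notin B$. This proves 1), and 2) follows from transitivity of forking.
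\end{proof}

The main result of this section is the following.

\begin{thm}\label{locfin}
In a forking geometry, the closure of a finite set is finite.
\end{thm}

Suppose not, and take an infinite flat of least dimension $d$. Then $d\geq2$. Localize at $d-2$ independent points of this flat and pass to the associated geometry, using Lemma~\ref{reduce}. The flat becomes a line. It still has infinitely many points, because all flats of dimension $d-1$ were finite. So it suffices to prove that every line in a forking geometry is finite.

\begin{context}
For the rest of the section $P$ is a forking geometry. Its base is added to every closure and every independence statement without further mention. A line is a definable set, and we identify it with its code. Thus a line is definable from any two of its points, and the common point of two distinct lines which meet is definable from them. For a line $G$, let $G^*$ be the algebraic closure of the set of all points of $G$. This set contains $\acl(G)$ and is $\acl(G)$-invariant. By the definition of $\cl$,
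\begin{equation}\label{star}
\text{if $x_1,\dots,x_n$ are $\cl$-independent over $G$, then } x_1\dots x_n\ind G^* .
\end{equation}
\end{context}

\begin{lemma}\label{skew}
If $F$ and $G$ are lines with $F\ind G$, then $Fxx'\ind G^*$ for all points $x,x'$ of $F$.
\end{lemma}

\begin{proof}
By extension there are distinct points $a,a'$ of $F$ with $aa'\ind_F G$, and then distinct points $b,b'$ of $G$ with $bb'\ind_G aa'$. It follows that $aa'\ind bb'$, so $F$ and $G$ span a flat of dimension four. Any two distinct points of $F$ are therefore $\cl$-independent over $G$, and \eqref{star} applies.
\end{proof}

\begin{defn}
A line $F$ is \emph{tied} to a line $G$ if there are a point $x$ of $F$ and a f.g.\ closed set $D$ containing $F$ and $G$ such that $x\ind_F D$ and $x\dep_D G^*$.
\end{defn}

\begin{observation}\label{first}
Suppose that $D$ is f.g.\ closed and contains the lines $F,G_1,\dots,G_n$, that $x$ is a point of $F$ with $x\ind_F D$, and that $k_i\in G_i^*$. If $x\dep_D k_1\dots k_n$, then $F$ is tied to some $G_i$. To see this, take the least $i$ with $x\dep_D k_1\dots k_i$ and add the earlier $k_j$ to $D$.
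\end{observation}

We show first that independent lines are not tied, and next that intersecting lines are not tied. A walk in a plane then rules out infinite lines.

\begin{lemma}\label{tieone}
If $F\ind G$, then $F$ is not tied to $G$.
\end{lemma}

\begin{proof}
Suppose $x$ and $D$ witness that it is, and choose $k\in G^*$ with $x\dep_D k$. Let $B=\acl(FG)$ and $S=\acl(FG^*)$. Lemma~\ref{copy}, with base $B$, gives $u\in\acl(Bx)\setminus B$ and $\bar D\ind_B u$ with $u\in\acl(\bar DS)$. By Theorem~\ref{pairs}, there are conjugates $u',u''$ of $u$ over $B$ with $u'u''\dep_B S$. But $u',u''\in\acl(Bx'x'')$ for some points $x',x''$ of $F$, and $x'x''\ind_B S$ by Lemma~\ref{skew}. This is a contradiction.
\end{proof}

\begin{lemma}\label{tietwo}
If $G\neq F$ meets $F$ in a point $z\notin\acl(F)$, then $F$ is not tied to $G$.
\end{lemma}

\begin{proof}
Suppose $x$ and $D$ witness that it is. We use Lemma~\ref{copy} twice to find a line independent from $F$ to which $F$ is tied.

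We first improve the witness. By Lemma~\ref{embedded}, $D$ is independent from $G^*$ over $D\cap G^*$. Choose an element of $G^*$ which forks with $x$ over $D$. By Lemma~\ref{chain}, there is a finite maximal chain of closed sets from $D\cap G^*$ to the closure of $D\cap G^*$ together with this element. Let $K'$ be the first member of the chain which forks with $x$ over $D$, and let $K$ be its predecessor. Write $K'=\acl(k)$ and replace $D$ by $\acl(DK)$. We now have
\[
G\in K\subseteq D,\qquad K\subsetneq K'\subseteq G^*,\qquad x\ind_F D,\qquad k\ind_K D,\qquad x\dep_D k,
\]
and no closed set lies strictly between $K$ and $K'$.

Apply Lemma~\ref{copy} to $x$ and $k$, with base $\acl(F)$ and with $A=Dk$. We obtain conjugates $D_ik_i$ of $Dk$ over $\acl(F)$, with $\bar D\ind_F Dk$, and an element $u\in\acl(\bar Dk_1\dots k_n)$ with $u\dep_D k$. So $k\ind_K D\bar D$, while $k$ forks with $k_1\dots k_n$ over $D\bar D$. Hence, for some $j$, the set $D'=\acl(D\bar Dk_1\dots k_{j-1})$ satisfies
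\[
k\ind_K D',\qquad k\dep_{D'}k_j .
\]

Let $G_j$ and $z_j$ be the copies of $G$ and $z$ in $D_j$. Then $k_j\in G_j^*$. We claim that $G_j\ind G$. Since $z_j\ind_F z$ and $z\notin\acl(F)$, we have $z_j\neq z$. So $z_j$ is not on $G$, and $z_j\ind G$. Applying \eqref{star} to a point of $G_j$ which is not on $F$ shows that $G_j\ind_{z_j}F$. Also $G_j\ind_{Fz_j}G$, because $D_j\ind_F D$. Thus $G_j\ind_{z_j}G$, and the claim follows. By Lemma~\ref{skew}, $G_j\ind K$.

Now apply Lemma~\ref{copy} to $k$ and $k_j$ over $D'$, with base $K$ and with $A=Dx$. The element it provides lies in $K'\setminus K$, so it generates $K'$ over $K$. We therefore obtain conjugates $D'_\ell k'_\ell$ of $D'k_j$ over $K'$, for $1\leq\ell\leq n'$, such that
\[
k\in\acl(\bar D'k'_1\dots k'_{n'}),\qquad \bar D'\ind_K Dx .
\]
It follows that $x\ind_F D\bar D'$, and that $x$ forks with $k'_1\dots k'_{n'}$ over $D\bar D'$. Let $H_\ell$ be the copy of $G_j$ in $D'_\ell$. Then $k'_\ell\in H_\ell^*$, so by Observation~\ref{first}, $F$ is tied to some $H_\ell$. But $H_\ell\ind K$ and $H_\ell\ind_K F$, so $H_\ell\ind F$. This contradicts Lemma~\ref{tieone}.
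\end{proof}

\begin{proof}[Proof of Theorem~\ref{locfin}]
Suppose $F$ is an infinite line. Only finitely many of its points lie in $\acl(F)$, so it has points $x,y\notin\acl(F)$ with $x\ind_F y$. These points are distinct, so $x\ind y$. On the other hand $x\dep F$: otherwise $x$ would be independent from two distinct points of $F$ chosen independently from $x$ over $F$. Hence $F\notin\acl(y)$.

Choose a line $L\equiv_y F$ with $L\ind_y Fx$. Then $L\neq F$, the two lines meet in $y$, and $y\notin\acl(L)$. The point $x$ is not on $L$, so $x\ind L^*$. Put
\[
X=\acl(Lx),\qquad Y=\acl(LF),\qquad E=X\cap Y .
\]
We record three properties of this configuration.
\begin{enumerate}
\item[(a)] $x\ind_F Y$, since $x\ind_F y$ and $x\ind_{Fy}L$. In particular $x\notin E$.
\item[(b)] $Y\subseteq\acl(XL^*)$, since $F\in\dcl(xy)$.
\item[(c)] $F\notin X$. Otherwise $y\in\acl(Lx)$, and $x\ind L^*$ would give $y\in\acl(L)$.
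\end{enumerate}

\medskip\noindent\textbf{Claim 1.} If $D\supseteq E$ is f.g.\ closed and $x\ind_E D$, then $x\ind_D L^*$.

\smallskip
If not, apply Lemma~\ref{copy} with base $E$ and with $A=Y$. We obtain $u\in X\setminus E$ and $\bar D\ind_E xY$ with $u\in\acl(\bar DL^*)$. By (a), $x\ind_F Y\bar D$. By Lemma~\ref{tietwo}, $F$ is not tied to $L$, so $x\ind_F Y\bar DL^*$. Hence $u\in\acl(Yx)\cap\acl(Y\bar DL^*)=Y$. But then $u\in X\cap Y=E$, a contradiction.

\medskip\noindent\textbf{Claim 2.} If $D\supseteq Y$ is f.g.\ closed, $x\ind_Y D$, and $a$ is any element with $a\ind_E D$, then $a\ind_D x$.

\smallskip
Suppose $a\dep_D x$. Choose $x'\equiv_Y x$ with $x'\ind_Y Dxa$, and let $X'=\acl(Lx')$. The hypotheses and the supposition still hold if we replace $D$ by $\acl(Dx')$. So we may assume $E\subseteq X'\subseteq D$. Apply Lemma~\ref{copy} to $a$ and $x$, with base $X'$ and with $A=Dx$. We obtain conjugates $D_ix_i$ of $Dx$ over $X'$, with $\bar D\ind_{X'}Dx$, and an element of $\acl(\bar Dx_1\dots x_n)$ which forks with $x$ over $D$. By (a), $x\ind_F D\bar D$. So $x$ forks with $x_1\dots x_n$ over $D\bar D$.

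Let $F_i$ be the copy of $F$ in $D_i$. Then $x_i$ is a point of $F_i$, so by Observation~\ref{first}, $F$ is tied to some $F_i$. Both $F$ and $F_i$ pass through $x'$, and $x'\notin\acl(F)$. The two lines are distinct, because $F_i\ind_{X'}F$ and, by (c), $F\notin X'$. This contradicts Lemma~\ref{tietwo} and proves the claim.

\medskip
Now let $X_0,Y_1,\dots,Y_n,X_n$ be given by Lemma~\ref{walk}, and let $a$ be the copy of $x$ in $X_n$. We show by induction that $a$ is independent over $E$ from each initial segment of this sequence. For $X_0$ this is part of Lemma~\ref{walk}. Suppose it holds for an initial segment with algebraic closure $D$. Recall that $L\in E$, so conjugation over $E$ preserves $L^*$.

If the next term is $Y_i$, then $Y_i\subseteq\acl(DL^*)$ by (b). As $a\equiv_E x$, Claim~1 gives $a\ind_D Y_i$. If the next term is $X_i$, then $X_i\ind_{Y_i}D$. Claim~2, conjugated to the pair $(X_i,Y_i)$, gives $a\ind_D X_i$. This completes the induction.

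At the last step we obtain $a\ind_E X_n$. Thus $a\in E$, contrary to (a).
\end{proof}

\section{Finiteness of Rank}\label{rank}

\begin{proof}[Proof of Theorem~\ref{main}]
1) Let $P$ be the set of realizations of $p$; it is $B$-definable. Suppose that $A\subseteq P$, $x\in P\setminus\cl(A)$, and $y_1,\dots,y_n\in\cl(A)$. Each type $\tp(y_i/BAy_1\dots y_{i-1})$ is a forking extension of $p$, and so is orthogonal to $p$. By induction, $x\ind_B Ay_1\dots y_n$. Thus $P$ is a forking pregeometry, and by Lemma~\ref{reduce}, $\hat P$ is a forking geometry.

Let $x\in P$ and let $A\supseteq B$ be any set with $\hat x\dep_B A$. By Fact~\ref{simple}, a Morley sequence in $\tp(\hat x/A)$ is not independent over $B$. By indiscernibility, all of its terms lie in the closure of a finite initial segment. That closure is finite by Theorem~\ref{locfin}, so the sequence is constant and $\hat x\in\acl(A)$. Hence $\SU(\hat x/B)=1$.

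2) Suppose $\omega\leq\SU(p)<\infty$. Then $p$ has an extension of rank exactly $\omega$. Since there is no infinite descending sequence of ordinals, this extension does not fork over $B$ together with finitely many elements. Enlarging $B$, we may assume $\SU(p)=\omega$.

The forking extensions of $p$ now have finite rank. If $x$ realizes a nonforking extension of $p$ to $D$ and $\SU(y/D)$ is finite, then $\SU(x/Dy)$ is infinite by Fact~\ref{simple}, so $x\ind_D y$. Thus $p$ is regular. Let $x$ realize $p$. By 1), $\SU(\hat x/B)=1$. Also $\SU(x/B\hat x)$ is finite, since $x$ forks with $\hat x$ over $B$. Hence $\SU(x/B)$ is finite, a contradiction.

If $T$ is supersimple, every type has ordinal rank. So each of the finitely many $1$-types over $\acl(\emptyset)$ in the home sort has finite rank.
\end{proof}

For stable theories, part 1) determines the geometry of every regular type over a finite set.

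\begin{cor}
Let $T$ be stable and $\aleph_0$-categorical, and let $p$ be a regular type over a f.g.\ closed set. Then $p$ is nonorthogonal to a strongly minimal set. Its geometry is degenerate, or is affine or projective over a finite field.
\end{cor}

\begin{proof}
The set $\hat P$ is definable, and its elements realize a single stationary type of rank one. So $\hat P$ is strongly minimal. The geometries of $\aleph_0$-categorical strongly minimal sets are as stated, by the theorem of Cherlin and Zil'ber; see \cite{CHL}.
\end{proof}

In the theories studied in \cite{BS}, the types of positive dimension have no regular types to account for them. Over finite sets, the same shortage occurs in every $\aleph_0$-categorical simple theory which is not supersimple.

\begin{cor}
If $T$ is not supersimple, then some nonalgebraic type over a f.g.\ closed set is orthogonal to all regular types over f.g.\ closed sets.
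\end{cor}

\begin{proof}
Take an element of infinite rank, and a maximal chain of closed subsets of its algebraic closure. The chain is finite by Lemma~\ref{chain}. So it has consecutive members $C\subsetneq\acl(Ca)$ with $\SU(a/C)$ infinite.

Suppose $\tp(a/C)$ is not orthogonal to a regular type $p$ over a f.g.\ closed set $B$. We may assume there are a realization $x$ of $p$ and a f.g.\ closed $D\supseteq BC$ with $a\ind_C D$, $x\ind_B D$ and $a\dep_D x$. Then $a\dep_D\hat x$. For otherwise $\hat x\ind_B Da$. The classes of the terms of a Morley sequence in $\tp(x/Da)$ would then be independent over $B$. By Lemma~\ref{reduce} so would the terms themselves, giving $x\ind_B Da$.

Apply Lemma~\ref{copy} to $a$ and $\hat x$ with base $C$. No closed set lies strictly between $C$ and $\acl(Ca)$, so $a$ is algebraic over $\bar D$ and finitely many conjugates of $\hat x$, where $\bar D\ind_C a$. By Theorem~\ref{main}, each of these conjugates has rank at most one over $\bar D$. Hence $\SU(a/C)$ is finite, a contradiction.
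\end{proof}

\begin{conclusion}
Two steps of the proof correspond to the two familiar sources of rank $\omega$. Lemma~\ref{walk} fails in the $\omega$-stable generic structures, where a generic walk can remember its origin forever. Lemma~\ref{tieone} fails for an infinite dimensional projective space over an algebraically closed field, where all lines are tied through the field. Section~\ref{lines} shows that, once walks forget, an infinite line forces behavior of the second kind.

The argument uses throughout that the regular type lies over a finite set. It says nothing about regular types which are based only on infinite sets. We also do not know whether an $\aleph_0$-categorical simple theory in which every type has finite weight must be supersimple.
\end{conclusion}

\end{document}
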